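\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The optimal blow-up rate of the critical norm\\ for the energy-supercritical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
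\maketitle

\begin{abstract}
Let $u$ solve $u_t=\Delta u+|u|^{p-1}u$ in $\R^n$, with $p>\frac{n+2}{n-2}$, and blow up at a finite time $T$. We prove that near every blow-up point the scale-invariant norm $\|u(t)\|_{L^q}$, $q=\frac{n(p-1)}2$, grows at least like $|\log(T-t)|^{1/q}$, provided $p$ is not one of the $n-3$ Sobolev exponents of lower dimensions. Self-similar solutions attain this rate. Nothing is assumed about sign, symmetry or the type of the blow-up. The proof is by compactness and rigidity: a failure of the bound produces a maximally symmetric blow-up limit which vanishes at the final time, and backward uniqueness shows that no such limit exists. At the excluded exponents we obtain a smaller power of the logarithm for nonnegative solutions.
\end{abstract}

\noindent\textbf{Keywords:} nonlinear heat equation, critical norm, blow-up rate, backward uniqueness. \textbf{MSC 2020:} 35K58, 35B44, 35B33.

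\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{CP}
\left\{\begin{array}{l}
u_t=\Delta u+|u|^{p-1}u,\\
u(\cdot,0)=u_0\in L^\infty(\R^n),
\end{array}\right.
\end{equation}
in dimension $n\ge3$ and in the \emph{energy-supercritical} range $p>p_S:=\frac{n+2}{n-2}$. Throughout we write
\[
\beta=\frac1{p-1},\qquad q=\frac{n(p-1)}2,\qquad m=\frac{2(p+1)}{p-1}=2+4\beta .
\]
The equation is invariant under $u\mapsto\la^{2\beta}u(\la x,\la^2t)$, and so is the \emph{critical norm} $\|\cdot\|_{L^q(\R^n)}$. The number $m$ is the dimension in which $p$ would be energy-critical. The condition $p>p_S$ is equivalent to $m<n$, and also to $q>p+1$.

Problem \eqref{CP} has a unique classical solution on a maximal interval $[0,T)$, and $\|u(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$ if $T<\infty$; see \cite{QS}. We call $a\in\R^n$ a \emph{blow-up point} if $u$ is unbounded in every neighbourhood of $(a,T)$. Brezis and Cazenave \cite{BC} asked whether the critical norm must blow up too. For $p>p_S$ it does, by work of Miura and Takahashi \cite{MT1,MT2}. The rate has remained open. The natural conjecture is a power of $|\log(T-t)|$, while the best general lower bound known to us, due to Barker, Miura and Takahashi \cite{BMT}, is a power of a fourfold iterated logarithm along a sequence of times.

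Our main result gives the optimal rate, at all times close to $T$, for all but finitely many $p$. The condition we need is
\begin{equation}\label{nonexc}
m\notin\mathbb Z,\qquad\text{that is,}\qquad p\ne\frac{k+2}{k-2}\quad\text{for }k=3,\dots,n-1 .
\end{equation}
It is no restriction when $n=3$. Below, $L^{q,\gamma}$ is the Lorentz space, and $L^{q,q}=L^q$.

\begin{theorem}\label{main}
Let $p>p_S$ satisfy \eqref{nonexc}, and let $u$ solve \eqref{CP} with $T<\infty$. For each $\gamma\in[2,\infty)$ there is $c=c(n,p,\gamma,u_0)>0$ such that, for every blow-up point $a$ and every $R>0$,
\begin{equation}\label{lorentz}
\liminf_{t\uparrow T}\frac{\|u(t)\|_{L^{q,\gamma}(B_R(a))}}{|\log(T-t)|^{1/\gamma}}\ \ge\ c .
\end{equation}
If also $u_0\in L^q(\R^n)$, then there is at least one blow-up point, and hence
\begin{equation}\label{rate}
\|u(t)\|_{L^q(\R^n)}\ \ge\ c'\,|\log(T-t)|^{1/q}
\end{equation}
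for some $c'>0$ and all $t$ close to $T$.
\end{theorem}

The local solutions with data merely in $L^q$ are bounded at positive times \cite{W,BC}, so \eqref{rate} holds for them as well. Since $\dot H^{s_c}\subset L^{q,2}$ for $s_c=\frac n2-2\beta$, the case $\gamma=2$ gives $\|u(t)\|_{\dot H^{s_c}}\gtrsim|\log(T-t)|^{1/2}$ whenever there is a blow-up point. Since $c$ does not depend on $a$, a solution for which $\|u(t)\|_{L^q}^q\lesssim|\log(T-t)|$ along some sequence $t\uparrow T$ has finitely many blow-up points.

These bounds cannot be improved. There are self-similar solutions
\[
u=(T-t)^{-\beta}\psi\big(x/\sqrt{T-t}\,\big),\qquad 0<\psi(y)\lesssim(1+|y|)^{-2\beta},
\]
for every $p>p_S$ if $n\le10$, and for $p_S<p<1+\frac6{n-10}$ if $n\ge11$ (see \cite{QS} and the references there). For them the quotient in \eqref{lorentz} is bounded above. Localized solutions with this behaviour are constructed for $n=3$ in \cite{CRS}. Some restriction on $p$ is also necessary: at $p=p_S$, where $m=n$, the four-dimensional solutions of \cite{Sc} blow up with bounded critical norm.

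Theorem \ref{main} comes from a statement about individual scales. It says that a singularity leaves a trace of at least self-similar size at \emph{every} scale larger than $\sqrt{T-t}$.

\begin{theorem}\label{trace}
Let $p>p_S$ satisfy \eqref{nonexc}, and let $u$ solve \eqref{CP} with $T<\infty$. There is $\eta=\eta(n,p,u_0)\in(0,1)$ such that, for every blow-up point $a$,
\begin{equation}\label{traceineq}
r^{4\beta-n}\int_{\R^n}u(x,t)^2\,e^{-|x-a|^2/4r^2}\,dx\ \ge\ \eta
\qquad\text{whenever}\quad \frac{T-t}\eta\le r^2\le\frac{\eta T}2 .
\end{equation}
\end{theorem}

At the exponents excluded by \eqref{nonexc}, lower-dimensional bubbles can concentrate along submanifolds \cite{DMW,DLMWZ}; see also \cite{DMWZ}. We do not know whether \eqref{rate} holds for these exponents. For nonnegative solutions we can still prove a power of a single logarithm.

\begin{theorem}\label{positive}
Let $p>p_S$ be arbitrary, and let $u$ solve \eqref{CP} with $u_0\ge0$ and $T<\infty$. There is $c>0$ such that, for every blow-up point $a$, every $R>0$ and all $t$ close enough to $T$,
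\[
\sup_{T/2\le t'\le t}\ \int_{B_R(a)}u(x,t')^q\,dx\ \ge\ c\,|\log(T-t)|^{\frac{n-m}{2n-m}} .
\]
\end{theorem}

We prove Theorem \ref{trace} by the scheme that Gustafson and Roxanas \cite{GR} used for the energy-critical equation, following Kenig--Merle \cite{KM} and Kenig--Koch \cite{KK}. One passes from a hypothetical counterexample to an extremal one, which vanishes at the final time away from its singularity. Small-energy regularity, the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, and unique continuation then force it to be trivial.

In \cite{GR} the extremal solution minimizes a critical norm. That norm supplies both the compactness and the exterior region of regularity which backward uniqueness needs. We cannot use any critical norm for these purposes, since our constants must not deteriorate as the norm grows. We therefore take compactness from the weighted energy of Giga and Kohn \cite{GK1,GK2}, which is bounded by the initial data. We obtain the region of regularity by \emph{maximizing the symmetry} of the counterexample.

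The paper is organized accordingly. Section \ref{ingredients} sets up a compact class of blow-up limits, each consisting of a function and a measure. Section \ref{pure} shows that under \eqref{nonexc} the measure vanishes whenever the function does; this is the only use of \eqref{nonexc}. Section \ref{extremal} constructs the maximally symmetric limit. Section \ref{rigidity} shows that it cannot exist, which proves Theorem \ref{trace}. Section \ref{rates} sums over scales to prove Theorems \ref{main} and \ref{positive}.

We close with the work nearest to ours, and refer to \cite{QS} for the general theory. Mizoguchi and Souplet \cite{MS} proved that the critical norm blows up whenever the blow-up is of Type I, that is, $\|u(t)\|_{L^\infty}\lesssim(T-t)^{-\beta}$. Miura and Takahashi removed this hypothesis for $p>p_S$, first for the upper limit \cite{MT1} and then for the limit \cite{MT2}. The use of the Giga--Kohn energy together with backward uniqueness for this question goes back to \cite{MT1}. The rate in \cite{BMT} is obtained from quantitative Carleman inequalities, in the manner of Tao's work on the Navier--Stokes equations \cite{Tao}. That paper also reaches the optimal rate under the additional hypothesis that $u$ stays bounded in $L^{q,\infty}$. Barker and Prange \cite{BP} had proved the analogous conditional result for Navier--Stokes, also by adding contributions from many scales. For radial solutions, the relation between blow-up and the size of the final profile was analysed by Matano and Merle \cite{MM}.

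Small-energy regularity for supercritical $p$ goes back to Chou, Du and Zheng \cite{CDZ}. Defect measures and tangent flows for \eqref{CP} were developed by Wang and Wei \cite{WW}, after Lin \cite{Lin} and Lin--Wang \cite{LW}. Wang and Wei proved that there is no defect measure when $m\notin\mathbb Z$. Sections \ref{ingredients} and \ref{pure} are thus versions of known results, which we prove in the form we need. The new ingredient is the rigidity theorem of Section \ref{rigidity}, which holds with no bound on any critical norm.

\begin{remark}
Only Theorem \ref{positive} uses the order structure of the equation. The proofs of Theorems \ref{main} and \ref{trace} apply to complex- or vector-valued solutions, with $u^2$ read as $|u|^2$.
\end{remark}

\section{Analytical preliminaries}\label{ingredients}

\subsection{The weighted energy}

A \emph{solution} on an open time interval $I$ is a classical solution on $\R^n\times I$ which is bounded on $\R^n\times J$ for each compact $J\subset I$. Its derivatives $\nabla u$, $D^2u$ and $u_t$ are then bounded on the same sets. For $z=(x,t)$ and $r>0$ we set
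\[
\delta_rz=(rx,r^2t),\qquad Q_r(z)=B_r(x)\times(t-r^2,t),\qquad u_{z,r}(z')=r^{2\beta}u(z+\delta_rz').
\]
We write $G_\tau(x)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$ and $\rho=G_1$.

Given a base point $z_0=(x_0,t_0)$, the similarity variables of \cite{GK1} are
\[
w(y,s)=\tau^\beta u(x_0+\sqrt\tau\,y,\ t_0-\tau),\qquad\tau=e^{-s}.
\]
They transform the equation into $\rho w_s=\dv(\rho\nabla w)-\beta\rho w+\rho|w|^{p-1}w$. Put
\[
e(w)=\tfrac12|\nabla w|^2+\tfrac\beta2w^2-\tfrac1{p+1}|w|^{p+1}.
\]
Multiplying the equation by $w_s$ and by $w$, and using $\frac12-\frac1{p+1}=\frac1m$, we get
\begin{equation}\label{local}
\begin{aligned}
\partial_s\big(\rho\,e(w)\big)&=\dv(\rho w_s\nabla w)-\rho w_s^2,\\
\rho\,e(w)&=\tfrac1m\rho|w|^{p+1}+\tfrac14\dv\big(\rho\nabla(w^2)\big)-\tfrac14\partial_s(\rho w^2).
\end{aligned}
\end{equation}
Hence $E=\int e(w)\rho\,dy$, $H=\int w^2\rho\,dy$ and $P=\int|w|^{p+1}\rho\,dy$ satisfy
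\begin{equation}\label{GK}
\frac{dE}{ds}=-\int w_s^2\rho\,dy,\qquad\frac{dH}{ds}=\frac4mP-4E .
\end{equation}
These identities hold as long as $t_0-\tau\in I$, even if $t_0$ lies beyond $I$. We write $E_{z_0}(\tau)$ and $H_{z_0}(\tau)$ when the base point matters. Thus $E_{z_0}$ is nondecreasing in $\tau$.

\begin{lemma}[\cite{GK2}]\label{GKlemma}
Suppose that $w$ is defined for all $s\ge s_0$. Then
\begin{equation}\label{HE}
0\le H(s)^{\frac{p+1}2}\le mE(s)\qquad\text{for }s\ge s_0 .
\end{equation}
If $E(s_0)\le\Lambda$, then for $s\ge s_0$
\[
H(s)+\int_s^{s+1}\!\!\int\big(|w|^{p+1}+|\nabla w|^2+w_s^2\big)\rho\,dy\,ds'\le C(n,p,\Lambda).
\]
\end{lemma}

\begin{proof}
By \eqref{GK} and Jensen's inequality, $H'\ge\frac4m\big(H^{\frac{p+1}2}-mE(s_1)\big)$ on $[s_1,\infty)$ for each $s_1\ge s_0$. If \eqref{HE} failed at $s_1$, then $H$ would blow up at a finite value of $s$, which is impossible. So $0\le E\le\Lambda$ and $H$ is bounded. Integrating \eqref{GK} bounds the terms in $w_s^2$ and $|w|^{p+1}$. Finally, $\frac12\int|\nabla w|^2\rho\le E+P$.
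\end{proof}

Fix $\Lambda>0$. Until Section \ref{rates}, constants depend only on $n$, $p$ and $\Lambda$ unless we say otherwise.

\begin{definition}
For $A>0$, $\cS_A$ is the set of solutions on $(-A,0)$ such that $E_z(\tau)\le\Lambda$ whenever $z=(x,t)$, $t\le0$, $\tau>0$ and $t-\tau>-A$.
\end{definition}

If $u\in\cS_A$ and $z=(x,t)$ with $-A<t\le0$, then the restriction of $u_{z,r}$ to negative times belongs to $\cS_{(A+t)/r^2}$. Lemma \ref{GKlemma}, applied with base points $(x,0)$, shows that for $u\in\cS_A$ and $-A<t_1<t_2<0$,
\begin{equation}\label{uloc}
\sup_{x\in\R^n}\int_{t_1}^{t_2}\!\!\int_{B_1(x)}\big(u^2+|u|^{p+1}+|\nabla u|^2+u_t^2\big)\le C(t_1,t_2).
\end{equation}

Let $u$ solve \eqref{CP} with $T<\infty$. For $z=(x,t)$ with $T/2<t-\tau<t\le T$, monotonicity gives $E_z(\tau)\le E_z(t-T/2)$. Therefore
\begin{equation}\label{member}
u_{(a,T),r}\in\cS_{T/2r^2}\qquad\text{for all }a\in\R^n,\ r>0,
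\end{equation}
provided we take
\[
\Lambda=1+\tfrac12T^{m/2}\|\nabla u(T/2)\|_{L^\infty}^2+\tfrac\beta2T^{2\beta}\|u(T/2)\|_{L^\infty}^2 .
\]

\subsection{Small-energy regularity}

\begin{lemma}\label{epsreg}
There is $\e_0=\e_0(n,p)>0$ with the following property. If $u$ is a solution on $(t_0-2r^2,t_0)$ and $E_z(r^2)\le\e_0$ for all $z\in Q_r(z_0)$, then $|u|\le16^\beta r^{-2\beta}$ in $Q_{r/2}(z_0)$.
\end{lemma}

\begin{proof}
We may take $z_0=0$ and $r=1$. Let $d(x,t)=\min(1-|x|,\sqrt{1+t})$. Fix $t'\in(-1,0)$, and let $z_1$ maximize $d^{2\beta}|u|$ on $\overline{B_1}\times[-1,t']$. Since $d\ge\frac12$ on $Q_{1/2}(0)$, it suffices to show that the maximum is at most $4^\beta$.

Suppose it is larger. Then $\la:=|u(z_1)|^{-1/2\beta}<d(z_1)/2$, so $Q_\la(z_1)\subset Q_1(0)$ and $d\ge d(z_1)/2$ on $Q_\la(z_1)$. Thus $\tilde u=u_{z_1,\la}$ satisfies $|\tilde u(0)|=1$ and $|\tilde u|\le4^\beta$ on $Q_1(0)$. Interior H\"older estimates give $\theta=\theta(n,p)\in(0,1)$ such that $|\tilde u|\ge\frac12$ on $\overline{Q_\theta(0)}$. Hence
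\[
H_{z_1}(\theta^2\la^2)\ge\tfrac14\theta^{4\beta}\int_{B_1}\rho\,dy .
\]
By \eqref{HE} and monotonicity, the left side is at most $(m\e_0)^{2/(p+1)}$. This is a contradiction if $\e_0$ is small.
\end{proof}

To pass to limits it is convenient to average the energy in time. Fix a nonnegative $\chi\in C_c^\infty((-\log4,0))$ with integral one. For a solution $u$ on an interval containing $[-4,0)$, take the origin as base point and define
\begin{equation}\label{avg}
\cE(u):=\int\chi E\,ds=\int\Big(\frac1m\chi P+\frac14\chi'H\Big)ds
=\iint\big(f_1|u|^{p+1}+f_2u^2\big)\,dx\,dt .
\end{equation}
The second equality comes from \eqref{GK}, and the third is a change of variables. The fixed functions $f_1,f_2$ are continuous, supported in $\{-4\le t\le-1\}$, and bounded by $Ce^{-|x|^2/16}$. The quantity $\cE(u_{z,r})$ is nondecreasing in $r$, and
\begin{equation}\label{sandwich}
E_z(r^2)\le\cE(u_{z,r})\le E_z(4r^2).
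\end{equation}

\begin{corollary}\label{nondeg}
If $u\in\cS_A$ is unbounded in $Q_\delta(0)$ for every small $\delta$, then $\cE(u_{0,r})\ge\e_0$ whenever $4r^2<A$.
\end{corollary}

\begin{proof}
Otherwise, by continuity, $\cE(u_{z,r})<\e_0$ for all $z\in Q_\delta(0)$, for some small $\delta\le r$. Then $E_z(\delta^2)<\e_0$ by \eqref{sandwich}, and Lemma \ref{epsreg} bounds $u$ in $Q_{\delta/2}(0)$.
\end{proof}

\subsection{Blow-up limits}

Let $\HH=\R^n\times(-\infty,0)$. We consider pairs $U=(v,\mu)$, where $v\in L^2_{loc}(\HH)$ and $\mu$ is a nonnegative Radon measure on $\HH$. Convergence of pairs means convergence of $v$ in $L^2_{loc}(\HH)$ and vague convergence of $\mu$; this topology is metrizable. We identify $u\in\cS_A$ with the pair $(u,|u|^{p+1}dx\,dt)$, extended by zero to $t\le-A$.

For $z\in\overline\HH$ and $r>0$, define $U_{z,r}=(v_{z,r},\mu_{z,r})$ by
\begin{equation}\label{scalemu}
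\mu_{z,r}(F)=r^{m-n-2}\mu(z+\delta_rF),\qquad F\subset\HH .
\end{equation}
This is consistent with the identification above, and $(U_{z,r})_{z',r'}=U_{z+\delta_rz',\,rr'}$. Following \eqref{avg}, we set
\[
\cE(U)=\int f_1\,d\mu+\iint f_2v^2\,dx\,dt .
\]

\begin{definition}
$\cL$ is the set of limits of sequences $u_k\in\cS_{A_k}$ with $A_k\to\infty$. We call such a sequence an \emph{approximating sequence} for its limit.
\end{definition}

\begin{proposition}\label{compact}
\begin{enumerate}
\item Every sequence $u_k\in\cS_{A_k}$ with $A_k\to\infty$ has a convergent subsequence. The set $\cL$ is compact, and $|v|^{p+1}dx\,dt\le\mu$ for $(v,\mu)\in\cL$.
\item Let $U_k\to U\in\cL$, where $(U_k)$ is either a sequence in $\cL$ or an approximating sequence. If $z_k\to z$ in $\overline\HH$ and $r_k\to r>0$, then
\[
(U_k)_{z_k,r_k}\to U_{z,r}\in\cL,\qquad\cE\big((U_k)_{z_k,r_k}\big)\to\cE(U_{z,r}).
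\]
\item For $U\in\cL$ and $z\in\overline\HH$, the function $r\mapsto\cE(U_{z,r})$ is nonnegative and nondecreasing.
\end{enumerate}
\end{proposition}

\begin{proof}
Subsequences converge by \eqref{uloc}, Rellich's theorem and the weak compactness of measures. A diagonal argument then shows that $\cL$ is compact, and Fatou's lemma gives $|v|^{p+1}dx\,dt\le\mu$.

The rescalings act continuously on pairs, and they map approximating sequences to approximating sequences. The bounds \eqref{uloc} on $u^2$ and $|u|^{p+1}$ pass to the limit. By the Gaussian decay of $f_1$ and $f_2$, the contribution of $\{|x|>R\}$ to $\cE$ therefore tends to zero as $R\to\infty$, uniformly on $\cL\cup\cS_5$. This gives the second statement, and the third follows by passing to the limit from solutions.
\end{proof}

For $U\in\cL$ we define the \emph{density} and the \emph{singular set} by
\[
\Theta(U;z)=\lim_{r\to0}\cE(U_{z,r})=\inf_{r>0}\cE(U_{z,r}),\qquad
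S(U)=\{z\in\overline\HH:\Theta(U;z)\ge\e_0\}.
\]
The density is an infimum of continuous functions of $z$, so $S(U)$ is closed. Note that $S(U)$ may contain points with $t=0$.

\begin{lemma}\label{lower}
There are $R_0\ge2$ and $c_0>0$ such that, with $D=\overline{B_{R_0}}\times[-4,-1]$, every $U=(v,\mu)\in\cL\cup\cS_5$ with $\cE(U)\ge\e_0$ satisfies $\mu(D)\ge c_0$.
\end{lemma}

\begin{proof}
Choose $R_0$ so that $\{|x|>R_0\}$ contributes at most $\e_0/2$ to $\cE$. By H\"older's inequality, the rest is at most $C\mu(D)+C\mu(D)^{2/(p+1)}$.
\end{proof}

\begin{proposition}\label{singular}
Let $U=(v,\mu)\in\cL$ and $S=S(U)$.
\begin{enumerate}
\item On $\overline\HH\setminus S$, the function $v$ is a classical solution, of class $C^{2,1}$ up to $t=0$. On $\HH\setminus S$ we have $\mu=|v|^{p+1}dx\,dt$. Each point of $\overline\HH\setminus S$ has a neighbourhood $O$ such that a given approximating sequence converges to $v$ uniformly on $O\cap\HH$.
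\item For almost every $t<0$, the slice $S_t=\{x:(x,t)\in S\}$ has locally finite $\cH^{n-m}$ measure. In particular $S$ has Lebesgue measure zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z_0\notin S$, choose $r$ with $\cE(U_{z_0,r})<\e_0$, and let $(u_k)$ approximate $U$. By Proposition \ref{compact}, $\cE((u_k)_{z,r})<\e_0$ for all large $k$ and all $z\in\overline\HH$ in a fixed neighbourhood of $z_0$. We apply \eqref{sandwich} and Lemma \ref{epsreg} on a small cylinder, with vertex $z_0$ if $t_0=0$ and with a slightly later vertex if $t_0<0$. This bounds the $u_k$ uniformly near $z_0$. Interior parabolic estimates, which hold up to the top of a cylinder, give the first statement.

For the second, use the metric $\max(|x-x'|,|t-t'|^{1/2})$, and let $K\subset\HH$ be compact. By Lemma \ref{lower} applied to $U_{z,\varrho/R_0}$, the closed ball of radius $\varrho$ about any $z\in S\cap K$ has $\mu$-measure at least $c\varrho^{n+2-m}$. Taking a maximal $3\varrho$-separated subset of $S\cap K$, we see that for small $\varrho$ the set $S\cap K$ is covered by at most $C_K\varrho^{m-n-2}$ balls of radius $3\varrho$. Let $N_t(\varrho)$ be the number of these balls which meet the slice at time $t$. Then $\int N_t(\varrho)\,dt\lesssim C_K\varrho^{m-n}$. By Fatou's lemma along $\varrho=2^{-i}$, we have $\liminf\varrho^{n-m}N_t(\varrho)<\infty$ for almost every $t$. The statement follows by exhausting $\HH$ with compact sets.
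\end{proof}

\subsection{Tangent flows}

We call $U\in\cL$ \emph{self-similar} if $U_{0,r}=U$ for all $r>0$, and \emph{static} if $U_{(0,t),1}=U$ for all $t\le0$. Its space of translational symmetries is the linear space
\[
V(U)=\{h\in\R^n:\ U_{(\la h,0),1}=U\text{ for all }\la\in\R\}.
\]
Since $\Theta(U_{z,r};z')=\Theta(U;z+\delta_rz')$, the singular set shares every symmetry of $U$. A \emph{tangent flow} to $U$ at $z\in\overline\HH$ is a limit of $U_{z,r_i}$ with $r_i\to0$. Tangent flows exist, and belong to $\cL$, by Proposition \ref{compact}.

\begin{proposition}\label{tangent}
Let $U'$ be a tangent flow to $U\in\cL$ at $z=(x,t)\in S(U)$.
\begin{enumerate}
\item $U'$ is self-similar, and $0\in S(U')$.
\item $V(U)\subset V(U')$, and $U'$ is static if $U$ is.
\item Suppose that $U$ is self-similar. If $t=0$, then $x\in V(U')$. If $t<0$, then $U'$ is static.
\end{enumerate}
\end{proposition}

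\begin{proof}
For every $r>0$ we have $\cE(U'_{0,r})=\lim_i\cE(U_{z,rr_i})=\Theta(U;z)\ge\e_0$. So $0\in S(U')$.

Let $(u_k)$ approximate $U'=(v',\mu')$, and let $w_k$ denote $u_k$ in similarity variables based at the origin. Since $\cE(U'_{0,r})$ does not depend on $r$, \eqref{GK} and \eqref{sandwich} show that $\partial_sw_k\to0$ in $L^2_{loc}$. In particular $v'$ is self-similar. To treat the measure, combine the two identities \eqref{local}:
\[
\tfrac1m\partial_s\big(\rho|w|^{p+1}\big)=\dv(\rho w_s\nabla w)-\rho w_s^2-\tfrac12\dv\big(\rho\nabla(ww_s)\big)+\tfrac12\partial_s(\rho ww_s).
\]
For $w=w_k$ every term on the right tends to zero as a distribution, because $w_k$ and $\nabla w_k$ are bounded in $L^2_{loc}$. So the limit of $|w_k|^{p+1}dy\,ds$ is invariant under translations in $s$. This says exactly that $\mu'_{0,r}=\mu'$ for all $r$.

The symmetries in the second statement hold for each $U_{z,r_i}$, hence for the limit.

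Finally, let $U$ be self-similar. If $t=0$ and $\la>0$, or if $t<0$ and $\la\ge1$, then
\[
U_{z,r}=U_{\delta_\la z,\la r}=(U_{z,r})_{\zeta,\la},\qquad
\zeta=\Big(\frac{(\la-1)x}r,\frac{(\la^2-1)t}{r^2}\Big)\in\overline\HH .
\]
When $t=0$, take $r=r_i$ and $\la=1+hr_i$ with $h\in\R$, so that $\zeta=(hx,0)$. When $t<0$, take $r=r_i$ and $\la=1+hr_i^2$ with $h\ge0$, so that $\zeta\to(0,2ht)$. Letting $i\to\infty$ and using Proposition \ref{compact} gives the third statement.
\end{proof}

\section{Absence of pure concentration}\label{pure}

This section shows that a blow-up limit cannot consist of a measure alone. The result is a special case of the strong convergence theorem of Wang and Wei \cite{WW}, and the proof is a dimension reduction of the kind used in \cite{Lin}.

\begin{theorem}\label{nopure}
If $m\notin\mathbb Z$ and $(0,\mu)\in\cL$, then $\mu=0$.
\end{theorem}

\begin{proof}
Call $U=(0,\mu)\in\cL$ \emph{pure} if $\mu\ne0$. The support of $\mu$ in $\HH$ is then contained in $S(U)$, by Proposition \ref{singular}. A tangent flow to a pure $U$ at a point of $S(U)$ is again pure, since its first component vanishes and its energy is at least $\e_0$.

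Suppose that a pure element exists. A tangent flow at a point of the support of its measure is pure and self-similar. Repeating this step once more, at a point with $t<0$, gives a pure element which is both self-similar and static, by Proposition \ref{tangent}. Among all pure, self-similar, static elements, choose $U=(0,\mu)$ for which the dimension $j$ of $V=V(U)$ is largest. Since $U$ is static, $\mu=\sigma\otimes dt$ for a nonzero Radon measure $\sigma$ on $\R^n$.

We claim that $\supp\sigma\subset V$. If $x\in\supp\sigma$, then $(x,t)\in S(U)$ for all $t<0$, and hence $(x,0)\in S(U)$. A tangent flow at $(x,0)$ is pure, self-similar and static, and it is invariant under translations by $V+\R x$. The maximality of $j$ forces $x\in V$.

Thus $\sigma$ is supported in $V$ and invariant under $V$, so it is a positive multiple of $j$-dimensional Lebesgue measure on $V$. By \eqref{scalemu}, $\mu_{0,r}=r^{m-n+j}\mu$. Self-similarity now gives $m=n-j$, contrary to the hypothesis.
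\end{proof}

\section{A maximally symmetric blow-up limit}\label{extremal}

A failure of Theorem \ref{trace} leads to limits of the following kind.

\begin{definition}
$\cL_0$ is the set of $U\in\cL$ which have an approximating sequence $(u_k)$ such that, for some negative times $t_k\to0$,
\begin{equation}\label{vanish}
\int_{\R^n}u_k(x,t_k)^2e^{-|x|^2/4}\,dx\to0 .
\end{equation}
\end{definition}

We impose \eqref{vanish} on the approximating sequence because a general element of $\cL$ has no trace at $t=0$. The purpose of this section is to select a counterexample whose singularities at the final time are fully known.

\begin{theorem}\label{critical}
Suppose that some element of $\cL_0$ has a singular point on $\{t=0\}$. Then there is a self-similar $U_c=(v_c,\mu_c)\in\cL_0$ such that, with $V=V(U_c)$,
\begin{equation}\label{spine}
S(U_c)\cap\{t=0\}=V\times\{0\},\qquad v_c(x,0)=0\quad\text{for }x\notin V .
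\end{equation}
\end{theorem}

The proof rests on the stability of $\cL_0$ under blow-up at the final time.

\begin{lemma}\label{stable}
Let $U=(v,\mu)\in\cL_0$ and $x_0\in\R^n$. Every tangent flow to $U$ at $(x_0,0)$ belongs to $\cL_0$. If $(x_0,0)\notin S(U)$, then $v(x_0,0)=0$.
\end{lemma}

\begin{proof}
Let $u_k$ and $t_k$ be as in \eqref{vanish}, and fix $r\in(0,1)$. Then $e^{-|x-x_0|^2/4r^2}\le C(x_0,r)e^{-|x|^2/4}$. Hence $(u_k)_{(x_0,0),r}$ satisfies \eqref{vanish} at the times $t_k/r^2$, and $U_{(x_0,0),r}\in\cL_0$. A diagonal argument shows that $\cL_0$ is closed, which proves the first assertion.

If $(x_0,0)\notin S(U)$, then by Proposition \ref{singular} the functions $u_k(\cdot,t_k)$ converge to $v(\cdot,0)$ uniformly near $x_0$. By \eqref{vanish}, the limit is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
Take a tangent flow at the given singular point. By Proposition \ref{tangent} and Lemma \ref{stable}, it is a self-similar element of $\cL_0$ which is singular at the origin. Among all such elements, choose $U_c$ so that $V=V(U_c)$ has the largest dimension. By invariance, $V\times\{0\}\subset S(U_c)$.

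Conversely, let $(x,0)\in S(U_c)$. A tangent flow $U'$ at this point is a self-similar element of $\cL_0$, singular at the origin, with $V(U')\supset V+\R x$. By maximality, $x\in V$. This proves the first part of \eqref{spine}, and the second follows from Lemma \ref{stable}.
\end{proof}

\section{Rigidity}\label{rigidity}

We now show that a limit which vanishes at the final time has no singularity there.

\begin{theorem}\label{rigid}
If $m\notin\mathbb Z$, then $S(U)\cap\{t=0\}=\emptyset$ for every $U\in\cL_0$.
\end{theorem}

Before proving this, we deduce Theorem \ref{trace}.

\begin{corollary}\label{unit}
Let $m\notin\mathbb Z$. There is $\eta=\eta(n,p,\Lambda)\in(0,1)$ such that, if $u\in\cS_{1/\eta}$ is unbounded in $Q_\delta(0)$ for every small $\delta$, then
\[
\int_{\R^n}u(x,t)^2e^{-|x|^2/4}\,dx\ge\eta\qquad\text{for all }t\in[-\eta,0).
\]
Consequently Theorem \ref{trace} holds.
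\end{corollary}

\begin{proof}
Otherwise, for each $k\ge2$, there are $u_k\in\cS_k$, unbounded near the origin, and $t_k\in[-1/k,0)$, for which the integral is less than $1/k$. A subsequence converges to some $U\in\cL_0$. By Corollary \ref{nondeg} and Proposition \ref{compact}, $\cE(U_{0,r})\ge\e_0$ for every $r>0$. So $0\in S(U)$, contradicting Theorem \ref{rigid}.

To obtain \eqref{traceineq}, apply the first statement to $u_{(a,T),r}$ at time $(t-T)/r^2$. This function belongs to $\cS_{1/\eta}$ by \eqref{member}, since $r^2\le\eta T/2$.
\end{proof}

The proof of Theorem \ref{rigid} uses two classical results. The first is \cite[Theorem 5.1]{ESS}, stated here with time reversed and for bounded functions.

\begin{theorem}[Backward uniqueness]\label{BU}
Let $\Omega\subset\R^n$ be an open half-space. Suppose that $v$ is bounded and continuous on $\Omega\times(-1,0]$, and that $v$, $\nabla v$, $D^2v$ and $v_t$ are square integrable on bounded subsets of $\Omega\times(-1,0)$. If
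\[
|v_t-\Delta v|\le C(|v|+|\nabla v|)\quad\text{in }\Omega\times(-1,0),\qquad v(\cdot,0)=0\quad\text{in }\Omega,
\]
then $v\equiv0$.
\end{theorem}

\begin{theorem}[Unique continuation \cite{Ar}]\label{UC}
Let $\Omega\subset\R^n$ be open and connected, and let $\psi\in C^2(\Omega)$ satisfy $|\Delta\psi|\le g\,(|\psi|+|\nabla\psi|)$ with $g$ locally bounded. If $\psi$ vanishes on a nonempty open set, then $\psi\equiv0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose the theorem is false. Let $U_c=(v,\mu)$ and $V$ be given by Theorem \ref{critical}, and write $S=S(U_c)$. Since $0\in S$, we have $\cE(U_c)\ge\e_0$.

We first exclude the case of full symmetry, in which backward uniqueness gives no information. Here we use the $L^2$ identity in the spirit of Levine \cite{Le}, with a base point placed \emph{after} the final time.

\begin{claim}\label{notODE}
$V\ne\R^n$.
\end{claim}

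\begin{proof}
Suppose that $V=\R^n$. The set $S\cap\HH$ is then invariant under all spatial translations and all dilations $\delta_r$. It has measure zero, so it is empty. By Proposition \ref{singular}, $v$ is a classical solution in $\HH$ and $\mu=|v|^{p+1}dx\,dt$. It is self-similar, independent of $x$, and nonzero because $\cE(U_c)>0$. Hence
\[
v=\pm\kappa(-t)^{-\beta},\qquad\kappa=\beta^\beta .
\]

Let $u_k$ and $t_k$ be as in \eqref{vanish}. We use similarity variables based at $(0,\frac12)$, so that $t<0$ corresponds to $s<\log2$. Denote by $E_k$, $H_k$, $P_k$ the quantities in \eqref{GK} for $u_k$. In these variables $|v|$ becomes
\[
b(s)=\kappa\Big(\frac\tau{\tau-1/2}\Big)^\beta\ge\kappa ,
\]
and the energy of $v$ is $\frac\beta2b^2-\frac1{p+1}b^{p+1}$. This tends to $-\infty$ as $s\uparrow\log2$. Choose $s_1<s_2<s_3<\log2$ so that it is negative on $[s_1,s_2]$. Choose also a nonnegative $\chi_1\in C_c^\infty((s_1,s_2))$ with integral one.

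The interval $[s_1,s_3]$ corresponds to a compact set of negative times, on which \eqref{uloc} controls the Gaussian tails. As in \eqref{avg}, it follows that
\[
\int\chi_1E_k\,ds=\int\Big(\frac1m\chi_1P_k+\frac14\chi_1'H_k\Big)ds
\ \longrightarrow\ \int\chi_1\Big(\frac\beta2b^2-\frac{b^{p+1}}{p+1}\Big)ds<0,
\]
and that $\int_{s_2}^{s_3}H_k\,ds\to\int_{s_2}^{s_3}b^2\,ds$.

For large $k$, monotonicity therefore gives $E_k<0$ on $[s_2,\log2)$. By \eqref{GK}, $H_k$ is increasing on this interval. Put $\tau_k=\frac12-t_k$. For large $k$ we have $\tau_k\le1$ and $-\log\tau_k>s_3$, so
\[
C\int u_k(x,t_k)^2e^{-|x|^2/4}dx\ \ge\ H_k(-\log\tau_k)\ \ge\ \frac1{s_3-s_2}\int_{s_2}^{s_3}H_k\,ds\ \ge\ \frac{\kappa^2}2 .
\]
This contradicts \eqref{vanish}.
\end{proof}

Fix a unit vector $\nu\in V^\perp$, and write $x'$ for the orthogonal projection of $x$ onto $V^\perp$.

\begin{claim}\label{halfspace}
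There is $R_1>0$ such that $\{x\cdot\nu>R_1\}\times(-1,0]$ is disjoint from $S$, and $v$ vanishes on this set.
\end{claim}

\begin{proof}
By \eqref{spine}, the compact set $\{x\in V^\perp:|x|=1\}\times\{0\}$ does not meet the closed set $S$. So for some $\delta>0$, neither does
\[
K=\{x\in V^\perp:|x|=1\}\times[-\delta^2,0].
\]
In particular $v$ is bounded on $K$. Let $|x'|\ge1/\delta$ and $-1\le t\le0$. A translation by an element of $V$, followed by the dilation $\delta_{1/|x'|}$, maps $(x,t)$ into $K$. By the symmetries of $U_c$,
\[
(x,t)\notin S\qquad\text{and}\qquad|v(x,t)|\le|x'|^{-2\beta}\max_K|v| .
\]
Take $R_1=1/\delta$. On $\{x\cdot\nu\ge R_1\}\times[-1,0]$ the function $v$ is bounded and of class $C^{2,1}$, and it satisfies $|v_t-\Delta v|\le C|v|$. It vanishes at $t=0$ by \eqref{spine}. The claim follows from Theorem \ref{BU}.
\end{proof}

By Proposition \ref{singular} we can choose $t\in(-1,0)$ for which $S_t$ has locally finite $\cH^{n-m}$ measure. Since $m>2$, the closed set $S_t$ has zero $\cH^{n-1}$ measure, so $\R^n\setminus S_t$ is connected. On this open set, self-similarity shows that $\psi=v(\cdot,t)$ solves
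\[
\Delta\psi+|\psi|^{p-1}\psi=\frac1{|t|}\Big(\beta\psi+\frac12x\cdot\nabla\psi\Big).
\]
By Claim \ref{halfspace} and Theorem \ref{UC}, $\psi=0$ on $\R^n\setminus S_t$. Using self-similarity once more, we find that $v=0$ almost everywhere in $\HH$. Theorem \ref{nopure} now gives $\mu=0$. Hence $\cE(U_c)=0$, a contradiction.
\end{proof}

\section{Blow-up rates}\label{rates}

In this section $u$ solves \eqref{CP} with $T<\infty$, $\Lambda$ is chosen as in \eqref{member}, and $\tau=T-t$. We first localize \eqref{traceineq} and add up the contributions of the different scales.

\begin{proof}[Proof of Theorem \ref{main}]
Let $a$ be a blow-up point, fix $R>0$, and consider the range of scales
\[
J=\{r>0:\ \tau/\eta\le r^2\le\tau^{1/2}\}.
\]
For small $\tau$, \eqref{traceineq} holds for every $r\in J$, and $\int_J\frac{dr}r=\frac14|\log\tau|-\frac12|\log\eta|$.

We claim that the exterior of $B_R(a)$ contributes little to \eqref{traceineq}. By \eqref{HE} with base points $(x,T)$, we have $G_\tau*u(t)^2\le C\tau^{-2\beta}$ on $\R^n$. Convolving with $G_{2r^2-\tau}$ gives the same bound for $G_{2r^2}*u(t)^2$. Hence, for $r\in J$,
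\[
r^{4\beta-n}\int_{|x-a|\ge R}u(x,t)^2e^{-|x-a|^2/4r^2}dx
\le C\Big(\frac{r^2}\tau\Big)^{2\beta}e^{-R^2/8r^2}
\le C\tau^{-\beta}e^{-R^2/8\sqrt\tau}.
\]
This is at most $\eta/2$ once $\tau$ is small.

Let $f^\sharp(|x|)$ be the symmetric decreasing rearrangement of $f=|u(t)|\mathbf 1_{B_R(a)}$, and put $g(\varrho)=\varrho^{2\beta}f^\sharp(\varrho)$. Since $2\beta=n/q$, the norms $\|g\|_{L^\gamma(d\varrho/\varrho)}$ and $\|f\|_{L^{q,\gamma}}$ are equivalent. By the Hardy--Littlewood rearrangement inequality, for $r\in J$,
\[
\frac\eta2\le r^{4\beta-n}\int_{\R^n}f^\sharp(|x|)^2e^{-|x|^2/4r^2}dx
=C_n\int_0^\infty g(\varrho)^2\,\phi\Big(\frac\varrho r\Big)\frac{d\varrho}\varrho ,
\]
where $\phi(\varrho)=\varrho^{n-4\beta}e^{-\varrho^2/4}$. Since $4\beta=m-2<n$, we have $\phi\in L^1(d\varrho/\varrho)$. Take the $L^{\gamma/2}(J,dr/r)$ norm of both sides, and use Young's inequality on the multiplicative group $(0,\infty)$. This gives
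\[
\frac\eta2\Big(\frac14|\log\tau|-\frac12|\log\eta|\Big)^{2/\gamma}\le C(n,p,\gamma)\,\|u(t)\|_{L^{q,\gamma}(B_R(a))}^2 ,
\]
and \eqref{lorentz} follows.

Now let $u_0\in L^q(\R^n)$. Then $u(T/2)\in L^q\cap W^{2,\infty}$, so $u(T/2)$ and $\nabla u(T/2)$ tend to zero at infinity. Put $r^2=T/5$. For $z=(x,t)$ with $T-r^2<t<T$,
\[
E_z(r^2)\le E_z(t-T/2)\longrightarrow0\qquad\text{as }|x|\to\infty,
\]
uniformly in $t$. By Lemma \ref{epsreg}, $u$ is bounded for $|x|$ large and $t$ close to $T$. If there were no blow-up point, $u$ would be bounded on $\R^n\times[0,T)$, which is impossible since $T<\infty$. So there is a blow-up point, and \eqref{rate} is \eqref{lorentz} with $\gamma=q$; note that $q>p+1>2$.
\end{proof}

When the solution has a limit at time $T$, Theorem \ref{trace} also shows that the limit determines the blow-up set.

\begin{corollary}
Let $p>p_S$ satisfy \eqref{nonexc}, and let $u_0\in H^1\cap L^\infty$. Suppose that the energy $\int\big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\big)dx$ is bounded below on $[0,T)$. Then $u(t)$ has a limit $u_T$ in $L^2$ as $t\uparrow T$. A point $a$ is a blow-up point if and only if $u_T\notin L^q(B_R(a))$ for every $R>0$.
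\end{corollary}

\begin{proof}
The energy identity gives $u_t\in L^2(\R^n\times(0,T))$, so the limit exists. It is bounded near any point which is not a blow-up point. If $a$ is a blow-up point, let $t\uparrow T$ in \eqref{traceineq} and apply H\"older's inequality on $B_R(a)$:
\[
\eta\le C\|u_T\|_{L^q(B_R(a))}^2+r^{4\beta-n}e^{-R^2/4r^2}\|u_T\|_{L^2}^2 .
\]
Letting $r\to0$ gives $\|u_T\|^2_{L^q(B_R(a))}\ge\eta/C$ for every $R>0$. This is impossible if the norm is finite for some $R$.
\end{proof}

Finally we allow integer $m$. For nonnegative solutions, Duhamel's formula takes the place of backward uniqueness, at the cost of a power of the norm.

\begin{proof}[Proof of Theorem \ref{positive}]
Let $N$ be the supremum in the statement. Let $r=2^{-i}$ satisfy
\begin{equation}\label{range}
2\tau\le r^2\le\min\big(T/10,\ R^2/R_0^2\big),
\end{equation}
and set $\tilde u=u_{(a,T),r}\in\cS_5$. By Corollary \ref{nondeg} and Lemma \ref{lower}, which do not use \eqref{nonexc}, we have $\iint_D\tilde u^{p+1}\ge c_0$. By scale invariance, $\iint_D\tilde u^q\le3N$. Since $p<p+1<q$, H\"older's inequality gives
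\[
\iint_D\tilde u^p\ge cN^{-\frac1{q-p-1}} .
\]
The time $\tilde t=-\tau/r^2$ lies in $[-\frac12,0)$. Since $\tilde u\ge0$, Duhamel's formula yields, for $|x|\le1$,
\[
\tilde u(x,\tilde t)\ge\iint_DG_{\tilde t-t'}(x-y)\,\tilde u(y,t')^p\,dy\,dt'\ge cN^{-\frac1{q-p-1}} .
\]
In the original variables this gives
\[
\int_{r/2<|x-a|<r}u(x,t)^q\,dx\ge cN^{-\frac q{q-p-1}} .
\]
These annuli are disjoint and lie in $B_R(a)$. For small $\tau$, at least $\frac12|\log\tau|$ dyadic values of $r$ satisfy \eqref{range}. Summing over them, we obtain $N^{1+\frac q{q-p-1}}\ge c|\log\tau|$. The theorem follows, because $\frac{q-p-1}{2q-p-1}=\frac{n-m}{2n-m}$.
\end{proof}

\end{document}
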